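# Class numbers in anticyclotomic towers: vanishing of μ, boundedness of the non-ℓ-part, and counterexamples to Washington's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogues of the Ferrero–Washington theorem and of Washington's theorem for the anticyclotomic $\mathbb Z_\ell$-extension of every imaginary quadratic field, with no restriction on the primes. The same holds for abelian extensions of such fields under a ramification condition. We then disprove Washington's 1975 conjecture on the non-$\ell$-part of class numbers in $\mathbb Z_\ell$-extensions. It fails for every $\ell$, and for $\ell\equiv2\pmod 3$ it already fails over $\mathbb Q(\zeta_9)$.

## 1. Introduction

Let $p^{e_n}$ be the $p$-part of the class number of the $n$-th layer of a $\mathbb Z_\ell$-extension of a number field. For $p=\ell$, Iwasawa proved that $e_n=\mu p^n+\lambda n+\nu$ for large $n$. For $p\ne\ell$, Washington made the following conjecture ([W1, p. 192]; see also [Ki, Conjecture 5.4]).

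**Conjecture.** There are constants $\mu,\nu$ such that $e_n=\mu\ell^n+\nu$ for all large $n$.

Lei and Vallières [LV] proved this law for the number of spanning trees in $\mathbb Z_\ell$-towers of graphs, and pointed out the agreement with the conjecture. We return to number fields.

Let $K$ be an imaginary quadratic field and $K_\infty=\bigcup K_n$ its anticyclotomic $\mathbb Z_\ell$-extension. For a finite extension $L/K$, put $L_n=LK_n$ and $e_n(L)=\operatorname{ord}_p h(L_n)$. Up to a shift of index, the $L_n$ are the layers of the $\mathbb Z_\ell$-extension $L_\infty/L$.

**Theorem A.** Let $K$, $\ell$, $p$ be arbitrary and let $F/K$ be a finite abelian extension. Assume:

$(*)$ every prime of $K$ not above $\ell$ whose ramification index in $F/K$ is divisible by $p$ is split over $\mathbb Q$.

1. If $p\neq\ell$, then $e_n(F)$ is eventually constant.
2. If $p=\ell$, then $\mu(F_\infty/F)=0$.

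Condition $(*)$ holds for $F=K$, and whenever $p\nmid[F:K]$. Some such condition is needed, by the examples in [Iw, W1].

**Corollary B.** For every finite abelian $F/K$ and every prime $p$, we have $\mu(FK'/F)=0$ for all but finitely many $\mathbb Z_p$-extensions $K'/K$.

**Theorem C.** For every prime $\ell$ and every odd prime $p\ne\ell$, Washington's conjecture is false. More precisely, there are $K$ and $L$ such that, for large $n$, the difference $e_n(L)-e_{n-1}(L)$ is $0$ for one parity of $n$ and at least $\varphi(\ell^n)$ for the other.

**Theorem D.** Let $K=\mathbb Q(\sqrt{-3})$, $L=\mathbb Q(\zeta_9)$, $p=3$ and $\ell\equiv 2\pmod 3$. If $\ell$ is odd, then for large $n$
$$e_n(L)-e_{n-1}(L)=\begin{cases}\varphi(\ell^n)&n\text{ even},\\ 0&n\text{ odd}.\end{cases}$$
For $\ell=2$ the parities are exchanged, so $e_n(L)=4^{\lceil n/2\rceil}/3+\text{const}$ for large $n$.

### Previous results

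For cyclotomic towers over abelian fields, the two assertions of Theorem A are the theorems of Washington [W2] and Ferrero–Washington [FW]. Over imaginary quadratic fields the following was known.

* For $p\ne\ell$, Lamplugh [La] proved boundedness in towers ramified at one split prime, and Kundu–Lei [KuL] treated the anticyclotomic tower over certain ray class fields. Both assume that $h_K=1$ and that $p,\ell\geq5$ split in $K$.
* For $p=\ell$ split in $K$, the $\mu$-invariants of the relevant $p$-adic $L$-functions were studied by Gillard [Gi] and Schneps [Sc], and in the anticyclotomic direction by Hida [H] and Finis [Fi]. So the new case of Corollary B is that of non-split $p$.
* For inert $p=\ell\nmid 6h_K$, Burungale–He–Kobayashi–Ota [BHKO] proved $\mu=0$ for the eigenspaces attached to certain self-dual Hecke characters.
* For $F=K$ and odd non-split $p$, Theorem A(2) was conjectured by Kundu and Washington [KW].

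Our results are ineffective in $n$, and Theorem C does not cover $p=2$.

### Method

We reduce elliptic units modulo an auxiliary inert prime $r$. As no $p$-adic $L$-function appears, the splitting of $p$ is irrelevant. Equidistribution of CM points and a theorem of Ihara turn divisibility of elliptic units into divisibility of one modular unit, which its Fourier expansion rules out.

This adapts the work of Vatsal [V] and Cornut [C] on Heegner points. The trace argument goes back to Washington [W2] and Sinnott [Si]. Reductions of elliptic units at inert primes also appear in [DHRV]. The counterexamples come from making a class group detect a Selmer group whose root number alternates with $n$, an alternation observed by Greenberg [Gr].

### Notation

Fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and $\overline{\mathbb Q}_p$, and normalize the $p$-adic valuation by $v(p)=1$. Let $O=\mathbb Z+\mathbb Z\omega$ be the ring of integers of $K$. Put $O_q=O\otimes\mathbb Z_q$, $\hat O=\prod O_q$ and $\hat K=\hat O\otimes\mathbb Q$.

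The Artin isomorphism $\hat K^\times/K^\times\to\operatorname{Gal}(K^{ab}/K)$, $t\mapsto\sigma_t$, sends uniformizers to geometric Frobenius elements. We use it to view Galois characters as characters of $\hat K^\times$.

Put $\Gamma=\operatorname{Gal}(K_\infty/K)$. Primes above $\ell$ and primes split over $\mathbb Q$ are finitely decomposed in $K_\infty$. All other primes split completely. Groups of units are often written additively.

## 2. Siegel units and supersingular points

Let $Y(M)$, for $M\ge3$, be the modular curve over $\mathbb Z[1/M]$ classifying elliptic curves $E$ with a group isomorphism $\iota:O/M\to E[M]$. Let $X(M)$ be its compactification.

Let $GL(\hat K)\cong GL_2(\mathbb A_f)$ be the group of $\mathbb A_f$-linear automorphisms of $\hat K$. It contains $\hat K^\times$ and acts on functions by $(\beta\phi)(x)=\phi(\beta^{-1}x)$. Each $\beta\in GL(\hat K)$ gives a CM point
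$$P(\beta)=\big(\mathbb C/(K\cap\beta\hat O),\ z\mapsto\beta(z/M)\big)\in Y(M)(K^{ab}),$$
and $\sigma_tP(\beta)=P(t\beta)$.

We use the following standard facts about the Siegel function $g(z,\Lambda)$, taken modulo roots of unity (see [KL] and [Ka, §§1–3]).

**(S1)** For a lattice $\Lambda\subset K$ and $z\in K\setminus\Lambda$, the value $g(z,\Lambda)$ lies in $K^{ab}$. It is an $\ell$-unit if $\ell$ divides the order of $z$ modulo $\Lambda$. By the distribution relation, $1_{z+\hat\Lambda}\mapsto g(z,\Lambda)$ extends to a homomorphism $\phi\mapsto g(\phi)$ on locally constant, compactly supported functions $\hat K\to\mathbb Z$ with $\phi(0)=0$. It satisfies $\sigma_tg(\phi)=g(t\phi)$. We extend $g$ linearly to other coefficients.

**(S2)** (Kronecker's limit formula.) The function $\sum_{x\in K}\phi(x)|x|^{-2s}$ vanishes at $s=0$, with derivative $-\log|g(\phi)|^2$.

**(S3)** Say that $\Phi$ has *level $N$* if it is supported on $\hat O$, factors through $O/N$, and vanishes at $0$. For $0\ne z\in O/N$, the Siegel function of the $N$-torsion point labelled by $z$ is a unit $U_z$ on $Y(12N^2)$. For integer-valued $\Phi$ of level $N$, the unit $U_\Phi=\prod U_z^{\Phi(z)}$ satisfies $U_\Phi(P(\beta))=g(\beta\Phi)$.

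Put $\Phi^+(x)=\Phi(x)+\Phi(-x)$. At a cusp where a basis $b_1,b_2$ of $O/N$ labels the points $1/N,\tau/N$ of $\mathbb C/(\mathbb Z+\mathbb Z\tau)$,
$$U_\Phi=\text{const}\cdot y^{\alpha}\prod_{i\ge1}\ \prod_{a\bmod N}(1-\zeta_N^ay^i)^{\Phi^+(ab_1+ib_2)},\qquad y=e^{2\pi \sqrt{-1}\,\tau/N},\quad\alpha\in\mathbb Q.\tag{1}$$

Let $r\equiv-1\pmod M$ be a prime. All geometric components and all supersingular points of $X(M)_{\mathbb F_{r^2}}$ are defined over $\mathbb F_{r^2}$. We use two deep theorems.

**Ihara's theorem** [Ih]. A component of $X(M)_{\mathbb F_{r^2}}$ has no nontrivial connected finite étale cover in which all supersingular points split completely.

**Cornut–Vatsal theorem** [CV, Corollary 2.10 and §3]. Suppose that $r\ne\ell$ is inert in $K$, and write $\bar P$ for reduction at a fixed prime above $r$. Let $t_1,\dots,t_d\in\hat K^\times$ have $\ell$-components that are pairwise distinct modulo $K^\times\mathbb Q_\ell^\times$. Then, for all but finitely many points $P(\beta)$ with $\beta\in GL(K\otimes\mathbb Q_\ell)$,
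$$\{(\bar P(st_i\beta))_{i}: s\in\hat K^\times\}\ \supseteq\ \Sigma_1\times\dots\times\Sigma_d,$$
where $\Sigma_i$ is the set of supersingular points on the component containing $\bar P(t_i\beta)$.

**Lemma 1.** Suppose $12N^2p^k\mid M$, and let $\theta:\mathbb F_{r^2}^\times\to\mathbb Z/p^k$ be surjective. Let $\Phi$ have level $N$ and values in a finite $\mathbb Z/p^k$-module $A$. Suppose that
$$P\mapsto\sum_z\theta(U_z(P))\,\Phi(z)$$
is constant on the supersingular points of some component of $X(M)_{\mathbb F_{r^2}}$. Then for every basis $b_1,b_2$ of $O/N$,
$$\kappa:=\sum_{a\bmod N}\Phi^+(ab_1+b_2)\otimes\zeta_N^a=0\quad\text{in }A\otimes_{\mathbb Z}\mathbb Z[\zeta_N].$$

*Proof.* We may assume $A=\mathbb Z/p^i$ and lift $\Phi$ to an integer-valued function of level $N$. Every cusp has ramification index $M/12N^2$ over $X(12N^2)$. Hence $\operatorname{div}U_\Phi=p^iD$ on the given component, with $D$ a cuspidal divisor.

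In characteristic $r$, some constant multiple of $U_\Phi$ takes $p^i$-th power values at all supersingular points. Its $p^i$-th root defines an étale cover in which they split completely. This cover is trivial by Ihara's theorem, so $D$ is principal in characteristic $r$. Reduction is injective on the prime-to-$r$ torsion of the Jacobian, so $D$ is principal on the corresponding component over $\mathbb C$. Thus $U_\Phi=V^{p^i}$ there, with $V$ a modular unit of level $M$.

Multiplying $b_1$ by an element of $(\mathbb Z/N)^\times$ replaces $\kappa$ by a Galois conjugate. So we may assume that (1) is an expansion on this component. Divided by its leading term, $V$ has the expansion $1-p^{-i}\kappa y+\cdots$.

This series has bounded denominators, because $V$ is modular for a congruence subgroup and has poles only at cusps. Its $p^i$-th power is integral, so it is integral by Gauss's lemma. Hence $p^i\mid\kappa$. ∎

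## 3. Indivisibility of elliptic units

### 3.1. Set-up

Fix a finite abelian extension $F/K$ and a character $\psi$ of $\operatorname{Gal}(F/K)$. Let $R$ be the ring of integers of a finite extension of $\mathbb Q_p$ containing the values of $\psi$.

* If $p\neq\ell$, assume $\zeta_{2\ell}\in R$, and let $\ell^m$ be the number of $\ell$-power roots of unity in $R$.
* If $p=\ell$, put $m=0$.

Let $\mathfrak f$ be the prime-to-$\ell$ part of the conductor of $\psi$. Put $\delta=0$ if $\psi$ has order prime to $p$. Otherwise put $\delta=\#\{q\text{ prime}:q\mid \mathrm N\mathfrak f\}/(p-1)$. Let $\mathfrak a=\{x\in R:v(x)>\delta\}$.

Choose $c\ge\max(2,m)$ such that $\psi$ is trivial on $1+\ell^cO_\ell$. For $j\geq0$, let $\phi_j$ be the indicator function of
$$\{x\in\hat O:\ x\equiv1\bmod\mathfrak f,\quad x_\ell\in1+\ell^c(\mathbb Z_\ell+\ell^j\mathbb Z_\ell\omega)\}.$$
Let $W_j$ be the intersection of this set with $\hat O^\times$. Put $W_\infty=\bigcap W_j$ and $G_j=\hat K^\times/K^\times W_j$ for $j\le\infty$.

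We have $K^\times\cap W_0=1$. So $W_0/W_\infty\cong\mathbb Z_\ell$ is an open subgroup of $G_\infty$, and $W_j/W_\infty$ is its subgroup of index $\ell^j$. Hence the torsion subgroup $\Delta$ of $G_\infty$ is finite, and $G_\infty/\Delta=\Gamma$.

Let $\rho$ be a character of $\Gamma$ of finite order, large enough that $\chi=\psi\rho$ is ramified at every prime above $\ell$. For any $j$ with $\rho(W_j)=1$, put
$$S_\chi=\sum_{t\in G_j}\chi(t)\,g(t\phi_j).$$

Let $E_n$ be the group of units of $F_n$ modulo torsion. If $\chi$ factors through $F_n$, then $S_\chi$ lies in the one-dimensional $\chi^{-1}$-eigenspace of $E_n\otimes\overline{\mathbb Q}$. Indeed, the $\ell$-units have the same $\chi^{-1}$-eigenspace as the units, since $\chi$ is ramified above $\ell$.

Suppose $t$ is trivial at the primes dividing $\mathfrak f\ell$ and has ideal $\mathfrak b^{-1}$. Then $x\mapsto x\mathfrak b$ is a bijection from $K\cap\operatorname{supp}(t\phi_j)$ to the integral ideals prime to $\mathfrak f\ell$ whose arithmetic Frobenius in $G_j$ is $t$. So (S2) gives
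$$\operatorname{Log}S_\chi=-L'(0,\chi),\tag{2}$$
where $\operatorname{Log}$ is the linear extension of $\log|\cdot|^2$. Since $L'(0,\chi)\neq0$, the element $S_\chi$ depends only on $\chi$.

### 3.2. The auxiliary prime

Let $\mathfrak d$ be the product of the primes of $K$ that are ramified over $\mathbb Q$ and prime to $\ell$. Let $N$ be the least positive integer in $\ell^{c+m}\mathfrak f\mathfrak d$. For $j\ge m$, define $\beta_j\in GL(K\otimes\mathbb Q_\ell)$ by $1\mapsto1$ and $\omega\mapsto\ell^{j-m}\omega$. Then $\phi_j=\beta_j\phi_m$, and $\phi_m$ has level $N$.

Let $M_0$ be divisible by $12N^2$ and by the conductor of $F/K$. Let $\Omega\supset F_\infty$ be the class field of
$$K^\times\cdot\{t\in\hat O^\times:t\equiv1\bmod M_0,\ t_\ell\in\mathbb Z_\ell^\times\}.$$
The norms of these ideles $t$ form an open subgroup of $\hat{\mathbb Z}^\times$, so $\Omega$ contains only finitely many roots of unity, say $w$.

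These ideles commute with $\beta_j$. Hence all the points $P(s\beta_j)\in Y(M_0)$, for $s\in\hat K^\times$, are defined over $\Omega$. So the torsion-free group
$$B=O_\Omega[1/M_0]^\times/\text{torsion}$$
contains every $E_n$, and every $g(s\beta_j\Phi)$ with $\Phi$ integer-valued of level $N$.

Choose an integer $k>\delta$, a multiple $M$ of $p^kwM_0\operatorname{disc}(K)$, and a prime $r\equiv-1\pmod M$. Then $r$ is inert in $K$. It splits completely in $\Omega/K$, since $-r\equiv1\pmod {M_0}$.

Fix a prime above $r$ and a surjection $\theta:\mathbb F_{r^2}^\times\to\mathbb Z/p^k$. Since $p^kw\mid r^2-1$, the map $\theta$ kills the $w$-th roots of unity. It therefore induces a homomorphism $\theta:B\to\mathbb Z/p^k$, which we extend linearly.

### 3.3. The key proposition

Let $\xi\in R$ be a primitive $\ell^m$-th root of unity. Writing $x_\ell=a+b\omega$, define a function of level $N$ by
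$$\phi^\xi(x)=\phi_0(x)\,\xi^{b/\ell^c}.$$
It is invariant under $W_\infty$, because $c\ge m$.

**Proposition 2.** For every large $j$ there is $s\in\hat K^\times$ such that
$$\sum_{t\in\Delta}\psi(t)\,\theta g(st\beta_j\phi^\xi)\not\equiv0\pmod{\mathfrak a}.\tag{3}$$

*Proof.* **Step 1: the part of $\Delta$ that commutes with $\beta_j$.** Let $\Delta_1\subset\Delta$ consist of the classes having a representative with $t_\ell\in\mathbb Q_\ell^\times$. Let $T=\prod T_q$, where

* $T_\ell=\mathbb Z_\ell^\times$;
* $T_q=O_q^\times\cup\varpi_qO_q^\times$ for $q\mid\mathrm N\mathfrak d$, with $\varpi_q$ a uniformizer;
* $T_q=O_q^\times$ for all other $q$.

We claim that $T/\pm W_\infty\to\Delta_1$ is a bijection. A power of any element of $T$ lies in $\mathbb Q^\times W_\infty$, so $T$ maps into $\Delta_1$.

Conversely, suppose $t_\ell\in\mathbb Q_\ell^\times$ and $t^a\in xW_\infty$ with $a\geq1$ and $x\in K^\times$. Then $x\in K\cap\mathbb Q_\ell=\mathbb Q$, the intersection being taken in $K\otimes\mathbb Q_\ell$. So the ideal of $t$ is invariant under conjugation, and a rational multiple of $t$ lies in $T$.

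If $t,t'\in T$ and $t'\in xtW_\infty$, then again $x\in\mathbb Q$, and comparing ideals gives $x=\pm1$. This proves the claim.

Choose representatives and put $\Phi=\sum_{t\in T/\pm W_\infty}\psi(t)\,t\phi^\xi$. This function has level $N$ and does not depend on $j$. Let $t_1=1,\dots,t_d$ represent $\Delta/\Delta_1$. Since $T$ commutes with $\beta_j$, the sum in (3) equals
$$\sum_{i=1}^d\psi(t_i)\sum_z\theta\big(U_z(\bar P(st_i\beta_j))\big)\Phi(z).$$

**Step 2: equidistribution.** The $t_i$ satisfy the hypothesis of the Cornut–Vatsal theorem. The points $P(\beta_j)$ are distinct, since their CM orders are. So for large $j$ we can let $\bar P(s\beta_j)$ run through $\Sigma_1$ while the other $d-1$ points stay fixed.

If (3) fails for all $s$, Lemma 1 therefore shows that $\kappa\in\mathfrak a\otimes\mathbb Z[\zeta_N]$ for every basis $b_1,b_2$. We shall find a basis for which this is false.

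**Step 3: local computation.** Since $-1\notin W_\infty$ and $\psi(-1)=1$,
$$\Phi^+=\sum_{t\in T/W_\infty}\psi(t)\,t\phi^\xi=\prod_q\Phi_q$$
is a product of functions on the $O_q$, with $\Phi_q=1_{O_q}$ for $q\nmid N$. Accordingly $\kappa=\bigotimes_{q^a\| N}\kappa_q$, with $\kappa_q\in R\otimes_{\mathbb Z}\mathbb Z[\zeta_{q^a}]$, and we may choose the basis separately at each $q$.

For an element of a free $R$-module, let $v$ denote the least valuation of its coordinates. Then $v(\kappa)=\sum v(\kappa_q)$. The linear relations among the $q^a$-th roots of unity are exactly those whose coefficients are periodic modulo $q^{a-1}$, over any coefficient ring. Hence
$$v(\kappa_q)\le v\big(\Phi_q(b_2+q^{a-1}b_1)-\Phi_q(b_2)\big).\tag{4}$$
There are three cases.

*Case $q=\ell$.* Take $b_1=\omega$ and $b_2=1$. The difference in (4) is $-1$ if $m=0$, and $\xi^{\ell^{m-1}}-1$ if $m>0$. Both are units, since $m>0$ implies $p\neq\ell$.

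*Case $q\mid\mathrm N\mathfrak d$, $q\nmid\mathrm N\mathfrak f$.* Here $a=1$ and $\Phi_q=1_{O_q}+\psi(\varpi_q)1_{\varpi_qO_q}$. Take $b_2=1$ and $b_1=\varpi_q-1$. The difference is the unit $\psi(\varpi_q)$.

*Case $q\mid\mathrm N\mathfrak f$.* Here $\Phi_q=\psi$ on $T_q$, and every nonzero value of $\Phi_q$ is a value of $\psi$. There are $u,u'\in T_q$, congruent modulo $q^{a-1}$, with $\psi(u)\neq\psi(u')$. For $a=1$ this holds because $\psi$ is ramified above $q$. For $a\geq2$, take $u=\varpi_q$ if $q\mid \mathrm N\mathfrak d$ and $u=1$ otherwise. By minimality of $N$, the character $\psi$ is nontrivial on $1+q^{a-1}u^{-1}O_q$, which provides $u'$.

Both $u$ and $u'$ are nonzero modulo $q$. If $(u'-u)/q^{a-1}$ and $u$ form a basis, take these as $b_1,b_2$. Otherwise choose $z$ independent of $u$ modulo $q$, and put $u''=u+q^{a-1}z$. Each of the pairs $(u,u'')$ and $(u',u'')$ then gives a basis in the same way, and $\Phi_q$ is nonconstant on one of them.

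So the difference in (4) can be made nonzero. It is then a root of unity or a difference of distinct values of $\psi$. Its valuation is at most $1/(p-1)$, and is $0$ if $\psi$ has order prime to $p$.

Altogether $v(\kappa)\le\delta$, a contradiction. ∎

For $\chi$ factoring through $F_n$, let $v(S_\chi)$ be the least valuation of the coordinates of $S_\chi$ in a basis of $E_n$.

**Proposition 3.** If $p\ne\ell$, then $v(S_{\psi\rho})\le\delta$ for all but finitely many $\rho$.

*Proof.* Let $\ell^j$ be the order of $\rho|_{W_0}$, which we may assume large. If $v(S_\chi)>\delta$, then $\theta(S_\chi)\equiv0\pmod{\mathfrak aR[\rho]}$.

The extension $R[\rho]/R$ is unramified of $\ell$-power degree. Its trace kills every $\ell$-power root of unity not in $R$. The subgroup of $G_j$ on which $\rho$ takes values in $R$ is $\Delta\times W_{j-m}/W_j$. Multiplying by $\chi(s)^{-1}$ and taking the trace gives, for every $s$,
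$$\sum_{t\in\Delta}\psi(t)\,\theta g(st\phi')\equiv0\pmod{\mathfrak a},\qquad \phi'=\sum_{u\in W_{j-m}/W_j}\rho(u)\,u\phi_j .$$

Now $\phi'(x)=\rho(x_\ell)\phi_{j-m}(x)$. For large $j$, the map $y\mapsto1+y\ell^{c+j-m}\omega$ is an isomorphism $\mathbb Z/\ell^m\to W_{j-m}/W_j$. Since $\rho$ is trivial on $\mathbb Z_\ell^\times$ and $c\ge m$, it follows that $\phi'=\beta_j\phi^\xi$, where $\xi=\rho(1+\ell^{c+j-m}\omega)$ has order $\ell^m$.

There are finitely many possible $\xi$, so this contradicts Proposition 2 for large $j$. ∎

## 4. Proofs of Theorem A and Corollary B

### 4.1. An index formula

For lattices $X,Y$ in one vector space, let $(X:Y)$ be the generalized index, that is, the determinant up to units of a linear map taking $X$ onto $Y$.

Let $n>n'$ with $n'$ large. Put $G=\operatorname{Gal}(F_n/K)$, $H=\operatorname{Gal}(F_n/F_{n'})$, $E'=E_n/E_n^H$, and
$$\eta=\frac1{|G|}\sum_{\chi|_H\ne1}S_\chi .$$
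Conjugating coefficients permutes the $S_\chi$, so $\eta\in E_n\otimes\mathbb Q$.

**Lemma 4.** We have $h(F_n)/h(F_{n'})=|H|\cdot[E_n^H:E_{n'}]\cdot(E':\mathbb Z[G]\eta)$, and $[E_n^H:E_{n'}]$ divides $|H|$.

*Proof.* The two fields have the same roots of unity. So $E_n^H/E_{n'}$ embeds in the group of homomorphisms from $H$ to these roots of unity, which proves the second assertion.

Let $I\subset\mathbb Z[G]$ be the augmentation ideal, let $I'=I/I^H$, and put $\mathcal L(u)=\sum_\sigma\log|\sigma u|^2\sigma^{-1}$. The regulators of $F_n$ and $F_{n'}$ are $(I:\mathcal LE_n)$ and $(I^H:\mathcal LE_{n'})$. Their quotient is $(I':\mathcal LE')/[E_n^H:E_{n'}]$.

The lattice $I'$ has index $|H|$ in $\mathbb Z[G]/\mathbb Z[G]^H$. By (2), multiplication by $\mathcal L\eta$ on the latter has eigenvalues $-L'(0,\chi)$. Hence
$$\prod_{\chi|_H\neq1}|L'(0,\chi)|=|H|\,(I':\mathcal LE')\,(E':\mathbb Z[G]\eta).$$
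Now apply the analytic class number formula to both fields. ∎

### 4.2. The case $p\ne\ell$

Take $n'=n-1$, and call $\chi$ *new* if $\chi|_H\ne1$. Let $R'$ be a $p$-adic integer ring containing all character values of $G$. Then $\mathcal E=E'\otimes R'$ is a direct summand of $E_n\otimes R'$. Let $\mathcal E_\chi$ be its $\chi^{-1}$-eigenlattice. Lemma 4 gives, with all sums over new $\chi$,
$$e_n(F)-e_{n-1}(F)=v\Big(\mathcal E:\bigoplus\mathcal E_\chi\Big)+\sum v(S_\chi)-v\Big(R'[G]\eta:\bigoplus R'S_\chi\Big).\tag{5}$$

Suppose $p\nmid[F:K]$. Then the first and last terms vanish, and Proposition 3 gives $e_n(F)\le e_{n-1}(F)$ for large $n$. So $e_n(F)$ is eventually constant.

### 4.3. The case $p=\ell\nmid[F:K]$

Now $G=\operatorname{Gal}(F/K)\times\Gamma_n$, where $\Gamma_n=\Gamma/\Gamma^{p^n}$. Take $R$ unramified and containing all character values of $\operatorname{Gal}(F/K)$. Fix $\psi$, so that $\mathfrak a=pR$.

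For large $n$, choose $j$ such that $W_j$ maps onto $\Gamma^{p^n}$, and put
$$u_n=\sum_{t\in\Delta}\psi(t)g(t\phi_j).$$
The group $\operatorname{Gal}(K^{ab}/K_n)$ acts on $u_n$ through $\psi^{-1}$. The $u_n$ are norm compatible, and $S_{\psi\rho}=\sum_{\gamma\in\Gamma_n}\rho(\gamma)\gamma u_n$.

Let $\tilde E_n$ be the group of elements of $O_\Omega[1/p]^\times/\text{torsion}$ fixed by $\operatorname{Gal}(\Omega/F_n)$. Their $w$-th powers are $p$-units of $F_n$. Let $X_n$ be the $\psi^{-1}$-component of $\tilde E_n\otimes R$. It contains $u_n$. It is free over $R$ of rank at most $p^n+d_1$, where $d_1$ is the number of primes of $F_\infty$ above $p$.

Consider the $\Gamma_n$-equivariant maps
$$X_n/pX_n\to(R/p)[\Gamma_n],\qquad x\mapsto\sum_\gamma\theta(\gamma x)\gamma^{-1}.$$
The images of the $u_n$ define an element of the power series ring $(R/p)[[\Gamma]]$. By Proposition 2 with $m=0$, this element is nonzero. Let $d_2$ be its order of vanishing.

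The image of $R[\Gamma_n]u_n$ in $X_n/pX_n$ then has dimension at least $p^n-d_2$. So
$$Q=X_n/(X_n^H+R[\Gamma_n]u_n)$$
is generated over $R$ by $d=d_1+d_2$ elements, with $d$ independent of $n$ and $n'$.

Let $\gamma$ generate $\Gamma$. Fix $n'$ large enough that $p^{n'-1}\geq d$ for every $\psi$. Then $\gamma^{p^{n'-1}}$ acts trivially on $Q/pQ$. For $i\ge n'$ it follows that $\gamma^{p^i}$ acts trivially on $Q/p^2Q$. Nakayama's lemma then gives
$$(1+\gamma^{p^i}+\dots+\gamma^{(p-1)p^i})Q=pQ .$$
The product of these operators over $n'\le i<n$ is the norm of $H$, which kills $Q$. Hence $p^{n-n'}Q=0$, and $Q$ has length at most $dn$.

The $\psi^{-1}$-component of $E'\otimes R$ embeds in $X_n/X_n^H$, and the $\psi^{-1}$-component of $\eta$ maps to $u_n/[F:K]$. So this component contributes at most $dn$ to $v(E':\mathbb Z[G]\eta)$. Lemma 4 now gives $e_n(F)=O(n)$, that is, $\mu=0$.

### 4.4. Extensions of degree divisible by $p$

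For an algebraic extension $\mathcal F$ of $K$, let $\mathcal U(\mathcal F)$ be the group of everywhere unramified classes in $H^1(\mathcal F,\mathbb F_p)$. If $p=\ell$, finiteness of $\mathcal U(F_\infty)$ is equivalent to $\mu=0$. If $p\ne\ell$, it is equivalent to $e_n(F)$ being eventually constant, since each $p$-class group in the tower is a direct summand of the next.

Let $F'/K$ be the largest subextension of $F/K$ of degree prime to $p$.

**Lemma 5.** Let $K'/K$ be a $\mathbb Z_\ell$-extension in which the primes of $K$ below those ramified in $F/F'$ are finitely decomposed. If $\mathcal U(F'K')$ is finite, so is $\mathcal U(FK')$.

*Proof.* The group $\Pi=\operatorname{Gal}(FK'/F'K')$ is a finite $p$-group, so it suffices to show that $\mathcal U(FK')^\Pi$ is finite. Since $H^2(\Pi,\mathbb F_p)$ is finite, a subgroup of finite index consists of restrictions of classes over $F'K'$.

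On each inertia group, such a class factors through the corresponding inertia subgroup of $\Pi$. Only finitely many primes ramify in $FK'/F'K'$. So these classes form a group containing $\mathcal U(F'K')$ with finite index. ∎

Sections 4.2 and 4.3 apply to $F'$. Under $(*)$, Lemma 5 applies with $K'=K_\infty$. This proves **Theorem A**. ∎

*Proof of Corollary B.* Let $\tilde K$ be the $\mathbb Z_p^2$-extension of $K$. Let $X$ be the Pontryagin dual of $\mathcal U(F'\tilde K)$, a compact module over $\mathbb F_p[[\operatorname{Gal}(\tilde K/K)]]$.

Let $K'$ be a $\mathbb Z_p$-extension in which the primes above $p$ are finitely decomposed, and let $\gamma$ generate $\operatorname{Gal}(\tilde K/K')$. By inflation–restriction, $\mathcal U(F'K')\to\mathcal U(F'\tilde K)^\gamma$ has finite kernel and cokernel. So $\mu(F'K'/F')=0$ if and only if $X/(\gamma-1)X$ is finite.

By Theorem A this holds for $K_\infty$. Hence $X$ is finitely generated and torsion. Distinct $K'$ give distinct height-one primes $(\gamma-1)$, so $X/(\gamma-1)X$ is finite for all but finitely many $K'$.

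Finally, each prime of $K$ has infinite decomposition group in $\tilde K$, so it is finitely decomposed in all but at most one $K'$. Apply Lemma 5. ∎

## 5. Counterexamples

In this section $p\neq\ell$ is odd, $K$ has a single prime $\mathfrak p$ above $p$, and $\mathbb F=\overline{\mathbb F}_p$. For a character $\chi:\operatorname{Gal}(\overline K/K)\to\mathbb F^\times$ and a subspace $\mathcal H\subset H^1(K_{\mathfrak p},\chi)$, let $\operatorname{Sel}(\chi,\mathcal H)$ be the space of classes in $H^1(K,\chi)$ that are unramified outside $\mathfrak p$ and lie in $\mathcal H$ at $\mathfrak p$.

Suppose that the restriction of $\chi$ to a decomposition group at $\mathfrak v$ is neither trivial nor cyclotomic. By local duality and the Euler characteristic formula, $H^1(K_{\mathfrak v},\chi)$ is then zero for $\mathfrak v\ne\mathfrak p$, and has dimension two for $\mathfrak v=\mathfrak p$.

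### 5.1. Class groups and Selmer groups

Let $F/K$ be abelian of degree prime to $p$. Let $L/F$ be a finite $p$-extension with group $\Pi$, with $L/K$ Galois. Assume that $L/F$ is ramified only above $\mathfrak p$ and above primes split in $K/\mathbb Q$.

For large $n$, the group $Z=\operatorname{Gal}(L_n/L_{n-1})$ has order $\ell$ and is central in $\operatorname{Gal}(L_n/K)$. The $p$-class group of $L_n$ is the direct sum of that of $L_{n-1}$ and a group $A_n^{\rm new}$ with no nonzero $Z$-invariants.

Let $\mathcal H_L(\chi)\subset H^1(K_{\mathfrak p},\chi)$ consist of the classes that become unramified over the completion of $L$.

**Lemma 6.** For large $n$,
$$\operatorname{Hom}(A_n^{\rm new},\mathbb F)^\Pi\cong\bigoplus_\chi\operatorname{Sel}(\chi,\mathcal H_L(\chi)),$$
where $\chi$ runs over the new $\mathbb F$-valued characters of $\operatorname{Gal}(F_n/K)$. Each summand injects into $\mathcal H_L(\chi)/H^1_{\rm ur}(K_{\mathfrak p},\chi)$.

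*Proof.* The group $Z$ acts trivially on $H^i(\Pi,\mathbb F)$. So inflation–restriction identifies the parts of $H^1(L_n,\mathbb F)^\Pi$ and $H^1(F_n,\mathbb F)$ on which $Z$ acts nontrivially. The latter part is $\bigoplus_{\chi\text{ new}} H^1(K,\chi)$.

It remains to determine which classes become unramified over $L_n$.

* At primes unramified in $L/F$, they are the unramified classes, since $p\nmid[F_n:K]$.
* At the finitely many split primes that ramify in $L/F$, the character $\chi$ has large order on the decomposition group. So the local cohomology vanishes.
* At $\mathfrak p$, which splits completely in $K_\infty$, the condition is $\mathcal H_L(\chi)$.

A class that is also unramified at $\mathfrak p$ gives a homomorphism on the new part of the $p$-class group of $F_n$. That part is zero by Theorem A. ∎

Since $\Pi$ is a $p$-group, $A_n^{\rm new}=0$ if and only if all the summands vanish.

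### 5.2. Parity

Let $\lambda$ be a Hecke character of $K$ whose theta series is a newform of weight two with trivial character. We also write $\lambda$ for the $p$-adic Galois character taking the value $\lambda(\mathfrak v)$ on an arithmetic Frobenius at $\mathfrak v$. Assume that its reduction $\bar\lambda$ is ramified at each prime other than $\mathfrak p$ at which $\lambda$ is ramified.

Let $\mathcal H_f\subset H^1(K_{\mathfrak p},\bar\lambda)$ be spanned by the reduction of the integral Bloch–Kato subgroup $H^1_f(K_{\mathfrak p},\lambda)$. The determinant pairing on $\operatorname{Ind}\bar\lambda$ gives a nondegenerate symmetric form on $H^1(K_{\mathfrak p},\bar\lambda)=H^1(\mathbb Q_p,\operatorname{Ind}\bar\lambda)$. For this form $\mathcal H_f$ is Lagrangian, that is, equal to its orthogonal complement.

Call a finite-order character $\rho$ *admissible* if:

* it has order prime to $p$ and is trivial on the ideles of $\mathbb Q$;
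* its conductor is $\ell^{a(\rho)}$ with $a(\rho)\geq1$, for some inert prime $\ell\neq p$ at which $\lambda$ is unramified;
* it is trivial on $K_{\mathfrak v}^\times$ for every other non-split prime $\mathfrak v$.

**Lemma 7.** For admissible $\rho$,
$$(-1)^{\dim\operatorname{Sel}(\bar\lambda\bar\rho,\mathcal H_f)}=(-1)^{a(\rho)}\epsilon(\lambda),$$
where $\epsilon$ denotes the root number.

*Proof.* The theta series $f$ of $\lambda\rho$ is a weight-two newform with trivial character. For every such newform and every odd $p$, Nekovář [N, Theorem B] proves that the corank of the Bloch–Kato Selmer group has the parity of $\operatorname{ord}_{s=1}L(f,s)$.

The quotient of this Selmer group by its divisible part carries the nondegenerate alternating Cassels–Tate pairing [Fl], compatible with the coefficients. So its $\pi$-torsion has even dimension, where $\pi$ is a uniformizer of the coefficient ring.

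The $\pi$-torsion of the whole Selmer group, with scalars extended to $\mathbb F$, is $\operatorname{Sel}(\bar\lambda\bar\rho,\mathcal H_f)$. This follows from Shapiro's lemma and three observations: $\bar\lambda\bar\rho\ne1$; the local cohomology vanishes at the ramified primes other than $\mathfrak p$; and $\rho$ is trivial at $\mathfrak p$. So the left side of the formula equals $\epsilon(\lambda\rho)$.

Compute local root numbers with an additive character trivial on $\mathbb A_{\mathbb Q}$. The two factors above a split prime multiply to $1$. The factors at infinity and at non-split primes other than $\ell$ do not depend on $\rho$.

At $\ell$, the unitary normalization of $\lambda$ is the unramified quadratic character. Twisting $\rho_\ell$ by it multiplies the root number by $(-1)^{a(\rho)+n_0}$, where $n_0$ depends only on the additive character. The root number of $\rho_\ell$ itself is $1$ by Fröhlich–Queyrut [FQ]. Hence $\epsilon(\lambda\rho)=(-1)^{a(\rho)}\epsilon(\lambda)$. ∎

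If $\ell$ is inert and $\lambda$ is unramified at $\ell$, then for large $n$ the characters of $\Gamma$ of order $\ell^n$ are admissible, and $a(\rho)-n$ is constant.

### 5.3. Proof of Theorem C

By Dirichlet's theorem, choose a prime $q>3$ with $q\equiv3\pmod4$ such that $p$ and $\ell$ are inert in $K=\mathbb Q(\sqrt{-q})$. Let $\lambda$ be a Hecke character with
$$\lambda((x))=\Big(\frac{x}{\sqrt{-q}}\Big)x .$$
It satisfies the assumptions of §5.2. Put $\psi=\bar\lambda$ and let $F$ be the field cut out by $\psi$. Then $p\nmid[F:K]$.

The principal prime $\mathfrak p=(p)$ splits completely in the Hilbert class field. So $\lambda$ takes values in $O_p^\times$ on the decomposition group at $\mathfrak p$, and it maps inertia onto $O_p^\times$. Thus the local character $\psi_{\mathfrak p}$ takes values in $\mathbb F_{p^2}^\times$ and has order $p^2-1$ on inertia. It follows that $\mathcal H_f$ is a line, spanned by a class $z_{\mathfrak p}$ with coefficients in $\mathbb F_{p^2}$.

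**Construction of $L$.** We claim that $z_{\mathfrak p}$ is the localization of a class $z\in H^1(K,\psi)$ that is unramified outside $\mathfrak p$ and a finite set $S$ of split primes.

By Poitou–Tate duality, it suffices to choose $S$ so that no nonzero class in $H^1(K,\psi^{-1}(1))$ is both unramified outside $\mathfrak p$ and trivial at $S$. The classes unramified outside $\mathfrak p$ form a finite-dimensional space. Each nonzero one restricts to a nonzero homomorphism over $F(\zeta_p)$, since $p\nmid[F(\zeta_p):K]$. By Chebotarev's theorem it is locally nontrivial at some split prime. So a suitable $S$ exists.

Let $L/F$ be the elementary abelian $p$-extension cut out by the restriction of $z$ to $F$. It satisfies the assumptions of §5.1.

**The local condition.** Over the completion of $F$, the homomorphisms to $\mathbb F$ that become unramified over $L$ are spanned by three elements: the unramified homomorphism, $z_{\mathfrak p}$, and the Frobenius twist of $z_{\mathfrak p}$. Their eigencharacters $1,\psi_{\mathfrak p},\psi_{\mathfrak p}^p$ are distinct. Therefore $\mathcal H_L(\chi)$ is

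* $\mathcal H_f$, if $\chi_{\mathfrak p}=\psi_{\mathfrak p}$;
* the Frobenius twist of $\mathcal H_f$, if $\chi_{\mathfrak p}=\psi_{\mathfrak p}^p$;
* the space of unramified classes, otherwise.

By Lemma 6, summands of the third kind vanish. Summands of the second kind are Frobenius twists of those of the first kind.

**The alternation.** A new character of the first kind is $\psi^i\bar\rho$, where $\rho$ is a character of $\Gamma$ of order $\ell^n$ and $i\equiv1\pmod{p^2-1}$. Then $\psi^{i-1}$ is unramified everywhere. All non-split primes of $K$ are principal. So the product of $\rho$ with the Teichmüller lift of $\psi^{i-1}$ is admissible, with the same conductor as $\rho$.

By Lemma 6 the corresponding summand has dimension at most one. By Lemma 7 its dimension is therefore $0$ if $(-1)^{a(\rho)}\epsilon(\lambda)=1$, and $1$ otherwise. This sign depends only on $n$ and alternates with $n$.

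Hence $A_n^{\rm new}=0$ for large $n$ of one parity. For the other parity, the characters $\psi\bar\rho$ show that $A_n^{\rm new}$ has $p$-rank at least $\varphi(\ell^n)$. Washington's conjecture would make $(e_n-e_{n-1})/\varphi(\ell^n)$ eventually constant, so it fails for $L_\infty/L$. ∎

### 5.4. Proof of Theorem D

Apply §5.1 with $F=K=\mathbb Q(\sqrt{-3})$ and $L=\mathbb Q(\zeta_9)$. Let $\lambda((x))=x$ for $x\equiv1\pmod3$. This is the character of the Fermat cubic. It is ramified only at $\mathfrak p$, and $\bar\lambda=1$.

We have
$$H^1(K_{\mathfrak p},\mathbb F)=H^1(\mathbb Q_3,\mathbb F)\oplus H^1(\mathbb Q_3,\mathbb F(1)).$$
For admissible $\rho$, the space $\mathcal H_L=\mathcal H_L(\bar\rho)$ is the first summand, spanned by the unramified and cyclotomic classes. It is Lagrangian.

**Which layers grow.** By Poitou–Tate duality, the classes in $H^1(K,\bar\rho)$ unramified outside $\mathfrak p$ have Lagrangian image $\mathcal Z$ at $\mathfrak p$. Lagrangians for a symmetric form fall into two families, which gives
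$$\dim(\mathcal Z\cap\mathcal H_L)-\dim(\mathcal Z\cap\mathcal H_f)\equiv\dim\mathcal H_L/(\mathcal H_L\cap\mathcal H_f)\pmod2.$$
Together with Lemma 7, this shows that the parity of $\dim\operatorname{Sel}(\bar\rho,\mathcal H_L)-a(\rho)$ is the same for all admissible $\rho$, whatever the prime in their conductor.

We evaluate it at the quadratic character of $K(\sqrt{-11})/K$, which is admissible with $a(\rho)=1$. Its induction to $\mathbb Q$ is the sum of the characters of $\mathbb Q(\sqrt{-11})$ and $\mathbb Q(\sqrt{33})$. Both fields have class number one, and $3$ splits in the first.

The condition $\mathcal H_L$ imposes nothing at $3$ on the first character, which contributes dimension one by class field theory. It imposes local triviality on the second, which contributes zero. Hence, for all admissible $\rho$,
$$\dim\operatorname{Sel}(\bar\rho,\mathcal H_L)\equiv a(\rho)\pmod2.$$

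Here $\Gamma$ is $O_\ell^\times/\mathbb Z_\ell^\times$ modulo torsion. A character of order $\ell^n$ has $a(\rho)=n+1$ for odd $\ell$, and $a(\rho)=n+2$ for $\ell=2$. Also $\mathcal H_L/H^1_{\rm ur}$ has dimension one. So Lemma 6 shows that, for large $n$, the difference $e_n(L)-e_{n-1}(L)$ is $0$ if $a(\rho)$ is even, and at least $\varphi(\ell^n)$ if $a(\rho)$ is odd.

**The upper bound.** Apply (5) to the abelian extension $L/K$, and separate the contributions of the $\varphi(\ell^n)$ new characters $\rho$ of $\Gamma_n$. Fix one such $\rho$.

The three characters $\psi$ of $\Pi=\operatorname{Gal}(L/K)$ have $\delta=0,\frac12,\frac12$. By Proposition 3, the middle term of (5) contributes at most $1$. The last index is the determinant of the character table of $\Pi$, which has valuation $\frac32$.

For the first index, put $R=\mathbb Z_3[\rho]$ and let $X$ be the $\rho^{-1}$-component of $E'\otimes R$. It is a lattice in the regular representation of $\Pi$. Let $X_0=X^\Pi$, and let $X_1$ be the kernel of the norm. The norm embeds $X/(X_0\oplus X_1)$ in $X_0/3X_0$, which has length one.

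The module $X_1$ is free of rank one over the discrete valuation ring $R[\sigma]/(1+\sigma+\sigma^2)$, where $\sigma$ generates $\Pi$. After extending scalars, its two eigenlattices span a sublattice whose index has valuation $v(\zeta_3-\zeta_3^2)=\frac12$. So the first term contributes at most $\frac32$.

Each $\rho$ therefore contributes at most $\frac32+1-\frac32=1$. Hence $e_n(L)-e_{n-1}(L)\le\varphi(\ell^n)$, which matches the lower bound. ∎

## References

[BHKO] A. Burungale, W. He, S. Kobayashi, K. Ota, *Hecke L-values, definite Shimura sets and mod ℓ non-vanishing*, arXiv:2408.13932.

[C] C. Cornut, *Mazur's conjecture on higher Heegner points*, Invent. Math. 148 (2002).

[CV] C. Cornut, V. Vatsal, *CM points and quaternion algebras*, Doc. Math. 10 (2005), 263–309.

[DHRV] H. Darmon, M. Harris, V. Rotger, A. Venkatesh, *The derived Hecke algebra for dihedral weight one forms*, Michigan Math. J. 72 (2022).

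[Fi] T. Finis, *The μ-invariant of anticyclotomic L-functions of imaginary quadratic fields*, J. reine angew. Math. 596 (2006).

[Fl] M. Flach, *A generalisation of the Cassels–Tate pairing*, J. reine angew. Math. 412 (1990).

[FQ] A. Fröhlich, J. Queyrut, *On the functional equation of the Artin L-function for characters of real representations*, Invent. Math. 20 (1973).

[FW] B. Ferrero, L. Washington, *The Iwasawa invariant $\mu_p$ vanishes for abelian number fields*, Ann. of Math. 109 (1979).

[Gi] R. Gillard, *Fonctions L p-adiques des corps quadratiques imaginaires et de leurs extensions abéliennes*, J. reine angew. Math. 358 (1985).

[Gr] R. Greenberg, *On the Birch and Swinnerton-Dyer conjecture*, Invent. Math. 72 (1983).

[H] H. Hida, *The Iwasawa μ-invariant of p-adic Hecke L-functions*, Ann. of Math. 172 (2010).

[Ih] Y. Ihara, *On modular curves over finite fields*, in Discrete Subgroups of Lie Groups and Applications to Moduli, Oxford Univ. Press, 1975.

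[Iw] K. Iwasawa, *On the μ-invariants of $\mathbb Z_\ell$-extensions*, in Number Theory, Algebraic Geometry and Commutative Algebra, Kinokuniya, 1973.

[Ka] K. Kato, *p-adic Hodge theory and values of zeta functions of modular forms*, Astérisque 295 (2004).

[Ki] A. Kirsch, *The unit norm index and p-class group in certain degree ℓ extensions*, arXiv:2011.01451.

[KL] D. Kubert, S. Lang, *Modular Units*, Springer, 1981.

[KuL] D. Kundu, A. Lei, *Growth of p-parts of ideal class groups and fine Selmer groups in $\mathbb Z_q$-extensions with $p\ne q$*, arXiv:2302.13744.

[KW] D. Kundu, L. Washington, *Heuristics for anti-cyclotomic $\mathbb Z_p$-extensions*, arXiv:2207.13199.

[La] J. Lamplugh, *An analogue of the Washington–Sinnott theorem for elliptic curves with complex multiplication I*, J. London Math. Soc. 91 (2015).

[LV] A. Lei, D. Vallières, *The non-ℓ-part of the number of spanning trees in abelian ℓ-towers of multigraphs*, arXiv:2201.05186.

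[N] J. Nekovář, *Some consequences of a formula of Mazur and Rubin for arithmetic local constants*, Algebra Number Theory 7 (2013), 1101–1120.

[Sc] L. Schneps, *On the μ-invariant of p-adic L-functions attached to elliptic curves with complex multiplication*, J. Number Theory 25 (1987).

[Si] W. Sinnott, *On a theorem of L. Washington*, Astérisque 147–148 (1987).

[V] V. Vatsal, *Uniform distribution of Heegner points*, Invent. Math. 148 (2002).

[W1] L. Washington, *Class numbers and $\mathbb Z_p$-extensions*, Math. Ann. 214 (1975).

[W2] L. Washington, *The non-p-part of the class number in a cyclotomic $\mathbb Z_p$-extension*, Invent. Math. 49 (1978).
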